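\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\Ovir}{\widehat{\mathcal{O}}^{\mathrm{vir}}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
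\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Rationality of stable pair series of fourfolds]{Rationality of the $K$-theoretic stable pair series of Calabi--Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant $K$-theoretic stable pair series of a Calabi--Yau fourfold, with Nekrasov's tautological insertion and arbitrary descendents, is a rational function, and we locate its poles. The result holds in every curve class and covers all projective and all toric Calabi--Yau fourfolds. When the tautological line bundle has odd degree on some curve, the insertion has to be twisted by a half determinant. Without descendents we prove a product formula, which shows that the connected series has only simple poles. We also deduce rationality in equivariant cohomology.
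\end{abstract}

\maketitle

\tableofcontents

\section{\textbf{Introduction}}

Pandharipande and Thomas \cite{PT} conjectured that the stable pair invariants of a threefold in a fixed curve class are the Laurent coefficients of a rational function. Known cases include Calabi--Yau threefolds \cite{Br,To} and, with descendents, toric threefolds \cite{PP} and superpositive curve classes \cite{AJ}. In $K$-theory, rationality is predicted by \cite{NO}, and it was proved for the capped one-leg vertex in \cite{S}.

Stable pair invariants of Calabi--Yau fourfolds were introduced by Cao, Maulik and Toda \cite{CMT}. Here the virtual dimension grows with the Euler characteristic, and one compensates with a tautological insertion. Cao, Kool and Monavari \cite{CKM} defined the $K$-theoretic series with the insertion of Nekrasov \cite{N}. Its foundations were supplied by Oh and Thomas \cite{OT}. For the canonical bundle of a toric threefold it is a one-parameter deformation of the series of the threefold.

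Closed formulas which are rational in each curve class were conjectured for the local resolved conifold in \cite{CKM}, and for numerical invariants attached to a divisor in \cite{CT}. For irreducible classes on a projective fourfold, Park \cite{Pa} reduced the invariants to those of stable sheaves. Karpov and Thimm \cite{KT} determined the primary invariants of Euler characteristic $0$ and $1$. A general wall-crossing formula was proved by Bojko, Kuhn, Liu and Thimm \cite{BKLT}. To our knowledge, rationality has remained open in general, in particular for toric fourfolds, where the fixed loci need not be isolated. We prove it here.

\subsection{The stable pair series with descendents}
Let $X$ be a smooth quasi-projective complex fourfold with a nowhere vanishing algebraic $4$-form $\Omega$. Let $T$ be a torus, possibly trivial, which acts on $X$ and preserves $\Omega$. We assume throughout:
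\begin{itemize}
\item[(P)] all $T$-invariant complete curves lie in one complete subset of $X$.
\end{itemize}
This holds if $X$ is projective, or the canonical bundle of a Fano threefold. It also holds if $X$ is toric in the sense of \cite{CKM} and $T$ is the three-dimensional torus preserving $\Omega$.

Let $P_n(X,\beta)$ be the moduli space of stable pairs $\cO_X\to F$ with $[F]=\beta$ and $\chi(F)=n$. Let $\bF$ be its universal sheaf, and $\Ovir$ its Oh--Thomas virtual structure sheaf. We use the orientation constructed in Proposition \ref{orientation}. Any orientation with the two properties listed there would do equally well.

For $\alpha\in K_T(X)$ put $\alpha^{[n]}=R\pi_*(\bF\otimes\alpha)$, where $\pi$ is the projection along $X$. A \emph{descendent} $\tau$ is a polynomial in the Adams operations $\psi^k(\alpha^{[n]})$, $k\in\Z\setminus\{0\}$. This includes all Schur functors of the $\alpha^{[n]}$ and of their duals. For an equivariant line bundle $M$, Nekrasov's insertion is
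\[
\mathcal N_M=\det(y^{-1}M^{[n]})^{1/2}\,\Lambda_{-y}\big((M^{[n]})^\vee\big).
\]
It agrees with the insertion of \cite{CKM} up to the sign $(-1)^{n+M\cdot\beta}$. Finally, let $\kappa=\sum m_iL_i$ be an integral combination of equivariant line bundles with
\begin{equation}\label{parity}
\textstyle\sum m_i=0,\qquad \kappa\cdot\beta'\equiv M\cdot\beta' \pmod 2\quad\text{for all effective }\beta'.
\end{equation}
One can take $\kappa=0$ if $M$ has even degrees, for instance if $M=\cO_X$. In general one can take $\kappa=L_1-L_2$ with $M=L_1\otimes L_2$, as in \cite{NO}. We define
\begin{equation}\label{series}
\sZ_\beta(\tau;q)=\sum_nq^n\,\chi\Big(P_n(X,\beta),\ \Ovir\otimes\mathcal N_M\otimes\det(\kappa^{[n]})^{1/2}\otimes\tau\Big).
\end{equation}
Its coefficients lie in the field $\kk=\Q(t^{1/2},y^{1/2})$, where $t$ stands for the characters of $T$.

\begin{thm}[See Theorem \ref{main}]
For all $\beta$ and $\tau$, the series $\sZ_\beta(\tau;q)$ is the expansion of a rational function of $q$. Its denominator is a product of a power of $q$ and of factors
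\[
1-t^w(qy^{\pm1/2})^k,
\]
where $k\geq1$ and $t^{w}$ is a square root of a character of $T$.
\end{thm}

The example in Section \ref{example} shows that the parity condition \eqref{parity} cannot be dropped.

Without descendents we obtain a fourfold analogue of the product formula of \cite{Br,To}. Let $\dv(\beta)$ be the greatest common divisor of the degrees of line bundles on $\beta$.

\begin{thm}[See Theorem \ref{product}]
Let $M=\cO_X$ and $\kappa=0$. Then
\[
\sum_\beta Q^\beta\sZ_\beta(1;q)=\prod_{\beta>0}\exp\Big(Q^\beta\Big(\ell_\beta(q)+\sum_{n>0}N_{n,\beta}\,(y^{-n/2}-y^{n/2})\,q^n\Big)\Big).
\]
Here $\ell_\beta\in\kk[q^{\pm1}]$. The coefficient $N_{n,\beta}$ is independent of $y$ and depends on $n$ only modulo $\dv(\beta)$.
\end{thm}

If $\dv(\beta)=1$, the sum over $n$ equals $N_{1,\beta}\,[y]/([y^{1/2}q][y^{1/2}q^{-1}])$, where $[x]=x^{1/2}-x^{-1/2}$. This is the function that appears in the conifold conjecture of \cite{CKM}.

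\begin{cor}[See Corollary \ref{cohomology}]
The descendent series in equivariant cohomology, with the Euler class of $M^{[n]}$ inserted, are rational. Their poles lie at $0$ and at roots of unity.
\end{cor}

We do not prove a symmetry under $q\mapsto q^{-1}$, nor a multiple cover formula for $N_{n,\beta}$.

\subsection{Strategy of the proof}
We enlarge the framing and consider pairs $\cO_X\oplus aL\to F$. Here $L$ is an ample line bundle and $a$ is a new equivariant weight. The fixed loci of the new torus are products of two stable pair spaces. For a suitable integrand, the localisation sum is a Laurent polynomial in $a$, so its expansions at $a=0$ and $a=\infty$ agree.

We attach no tautological insertion to the second framing. Then only finitely many Euler characteristics of the first pair contribute at $a=\infty$. If we omit the insertion for the first framing as well, we get a linear recursion, triangular in $\beta$. Its diagonal part is $1-z^{L\cdot\beta}\sigma$, where $z$ is the counting variable and $\sigma$ is the action of $\otimes L$ on descendents. Since $\sigma$ is locally finite, the solution is rational. The series \eqref{series} is then obtained from this special case by the same identity.

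Several ingredients are due to others. Splitting a framing and taking a limit of its weight to prove rationality is a technique of Smirnov \cite{S}, extended to all quiver varieties by Zhu \cite{Z}. Master spaces with two framings appear in \cite{Mo,J,BKLT}, and cancellation of poles by properness in \cite{O}. Periodicity under $\otimes L$ underlies the proofs for threefolds in \cite{Br,To,AJ}. The use of Jouanolou devices to put virtual classes on master spaces comes from \cite{KLT,BKLT}. Our argument needs no moduli of semistable sheaves and no wall-crossing formula.

\subsection{Outline of the paper}
Section 2 introduces framed pairs and constructs the orientation. Section 3 defines their virtual classes. Section 4 treats descendents. Section 5 proves the identity for two framings. Section 6 proves the main theorem and its applications.

\section{\textbf{Framed pairs and orientations}}

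\subsection{Definition}
Fix an equivariant smooth projective compactification $\Xb$ of $X$, with an equivariant ample line bundle $\cO(1)$. Degrees of curves are taken with respect to $\cO(1)$. There are finitely many effective classes in $H_2(X,\Z)$ of bounded degree.

Let $E$ be an equivariant vector bundle on $\Xb$. An \emph{$E$-pair} is a map $E\to F$ with cokernel of finite length, where $F$ is a pure one-dimensional sheaf with complete support in $X$. We allow $F=0$. The $E$-pairs with $[F]=\beta$ and $\chi(F)=n$ have a fine moduli space $P_n(E,\beta)$. It is open in the corresponding moduli space for $\Xb$, which is projective \cite{Li}.

We have $P_n(\cO,\beta)=P_n(X,\beta)$, and this is empty for $n\ll0$. Tensoring with a line bundle $L$ identifies $P_{n-L\cdot\beta}(X,\beta)$ with $P_n(L,\beta)$. By (P), the $T$-fixed pairs are supported in a fixed complete subset of $X$. Hence $P_n(E,\beta)^T$ is projective, for every equivariant structure on $E$.

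\begin{lem}\label{vanishing}
Given $d$, for $k\gg0$ we have $H^1(F\otimes M(k))=0$ for every stable pair $\cO_X\to F$ of degree at most $d$.
\end{lem}

\begin{proof}
A pure quotient of $F$, with the induced section, is a stable pair of degree at most $d$. Its Euler characteristic is therefore bounded below. So the Harder--Narasimhan slopes of $F$ are bounded below. Up to twists by $\cO(1)$, semistable one-dimensional sheaves of degree at most $d$ form a bounded family \cite[Theorem 3.3.7]{HL}. Now apply Serre vanishing to the Harder--Narasimhan factors.
\end{proof}

\subsection{The orientation}
Let $\fM$ be the derived stack of compactly supported sheaves on $X$ of dimension at most one. It is $(-2)$-shifted symplectic \cite{BD}. Its tangent complex is $\bT=\RHom_\pi(\bF,\bF)[1]$, with the Serre pairing $\theta:\bT\otimes\bT\to\cO[-2]$. We write $D=(-)^\vee[-2]$, so that $\theta$ identifies $\bT$ with $D\bT$.

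An orientation is a trivialisation of $\det\bT$ whose square is the trivialisation given by $\theta$. A complex of the form $N\oplus DN$ has a standard orientation. Exchanging $N$ and $DN$ multiplies it by $(-1)^{\rk N}$.

Karpov \cite{Ka} constructed canonical orientations of stable pair spaces by topological methods. We need two compatibilities, so we give an algebraic construction in which they are visible.

\begin{prop}\label{orientation}
The stack $\fM$ has an orientation $o$ with the following properties.
\begin{enumerate}
\item $o(F_1\oplus F_2)$ is the product of $o(F_1)$, $o(F_2)$ and the standard orientation of $\RHom(F_1,F_2)[1]\oplus\RHom(F_2,F_1)[1]$.
\item $o(F\otimes L)=o(F)$ for every line bundle $L$.
\end{enumerate}
\end{prop}

\begin{proof}
For an open subset $Y\subset X\times X$, let $K^{(3)}(Y)$ be the $K$-theory space of perfect complexes on $Y$ supported in codimension at least $3$. Let $F,G\in\fM$. The set $Z=\supp F\times\supp G$ is complete of dimension at most $2$. For $Y\supset Z$, the formula
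\[
\lambda_{F,G}(\xi)=\det R\Gamma\big(Y,(F^\vee\boxtimes G)\otimes\xi\big)
\]
defines a functor from the fundamental groupoid of $K^{(3)}(Y)$ to graded lines. It sends $0$ to $\C$, and the structure sheaf $\cO_\Delta$ of the diagonal to $\det\RHom(F,G)$.

By Chow's moving lemma, a cycle of codimension $p\geq4$ is rationally equivalent to one that misses $Z$. The rational equivalence is supported in codimension $p-1\geq3$. So it gives an equality in $\pi_0K^{(3)}$, up to sheaves of codimension greater than $p$. By descending induction on $p$, the class of $\cO_\Delta$ is a combination of sheaves whose supports miss $Z$. Remove these supports. We obtain an open set $Y\supset Z$ and a path from $\cO_\Delta$ to $0$ in $K^{(3)}(Y)$. The path gives a generator $\varepsilon(F,G)$ of $\det\RHom(F,G)$.

We claim that $\varepsilon(F,G)$ is independent of the choices. On a common $Y$, two paths differ by a loop. Its class $x\in K_1(Y)$ has coniveau at least $3$, and it acts on $\lambda_{F,G}$ by
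\[
\chi\big(x\cdot(F^\vee\boxtimes G)\big)\in K_1(\C)=\C^*.
\]
In $G_0(Z)$, the class of $F^\vee\boxtimes G$ is an integral combination of classes $Rh_*\cO_S$, where $h:S\to Z$ and $S$ is smooth projective of dimension at most $2$. Pull-back along a morphism of smooth varieties preserves the coniveau filtration on $K_*$ \cite{Gi}. Hence $h^*x=0$, and the claim follows from the projection formula.

One path serves all $(F,G)$ with $Z\subset Y$. So $\varepsilon$ is algebraic in families, and multiplicative under direct sums in each variable. Tensoring a path with $L^{-1}\boxtimes L$ gives another path from $\cO_\Delta$ to $0$. So $\varepsilon(F\otimes L,G\otimes L)=\varepsilon(F,G)$.

Finally, let $\xi^\dagger$ be the pull-back of $\xi^\vee[4]$ under the exchange of the factors. Serre duality on $Y$ pairs $\lambda_{F,G}(\xi)$ with $\lambda_{G,F}(\xi^\dagger)$, functorially in $\xi$. The form $\Omega$ gives $\cO_\Delta^\dagger\cong\cO_\Delta$, and for $\xi=\cO_\Delta$ we recover Serre duality on $X$. Since $\dagger$ takes a path from $\cO_\Delta$ to $0$ to another such path, $\varepsilon(F,G)$ and $\varepsilon(G,F)$ pair to $1$. Thus $\varepsilon(F,F)$ defines an orientation $o(F)$ satisfying (1) and (2).
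\end{proof}

\section{\textbf{Virtual classes of framed pairs}}

\subsection{Oh--Thomas classes}
We first fix notation. Let $V$ be an equivariant perfect complex on a scheme $S$ with trivial torus action, with weight spaces $V^w$. We identify $V$ with $\sum_wt^w\ch(V^w)\in H^*(S,\kk)$. If $\det V=t^we^c$, we put
\[
\det(V)^{1/2}=t^{w/2}e^{c/2},\qquad [V]=\det(V)^{1/2}\Lambda_{-1}(V^\vee).
\]

Let $J$ be a quasi-projective scheme. Let $\bE$ be an oriented perfect complex on $J$ of amplitude $[0,2]$, with a nondegenerate symmetric form $\bE\otimes\bE\to\cO[-2]$. Suppose that $\bE^\vee\to\mathbb L_J$ is an obstruction theory for which the intrinsic normal cone is isotropic. The square root Gysin map of \cite{OT}, applied to the cone, gives $[J]^\vir\in A_*(J)_\Q$. This map commutes with flat pull-back and specialisation, and is multiplicative under direct sums \cite{OT,KP,Pa}.

Suppose that a torus $H$ acts on these data. On $J^H$ we can write $\bE=\bE^\fix\oplus N\oplus DN$, with $N$ of nonzero weights. The standard orientation of $N\oplus DN$ orients $\bE^\fix$, and this defines $[J^H]^\vir$. For $H=\C^*$, the localisation theorem (\cite[Theorem 7.1]{OT}, \cite[Proposition A.5]{Pa}) states that
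\begin{equation}\label{localisation}
[J]^\vir=\iota_*\frac{[J^H]^\vir}{e(N)}.
\end{equation}
When $J^H$ is proper, the $K$-theoretic localisation and Riemann--Roch formulas of \cite{OT} give
\begin{equation}\label{chi}
\chi(J,\Ovir\otimes x)=\int_{[J^H]^\vir}\frac{\sqrt{\td}(\bE^\fix)\;x}{[N]}.
\end{equation}
We use \eqref{chi} as the definition for any cohomology class $x$ on $J^H$. Replacing a piece $N_0$ of $N$ by $DN_0$ multiplies both $[J^H]^\vir$ and $[N]$ by $(-1)^{\rk N_0}$. So \eqref{chi} does not depend on the choice of the half $N$.

\subsection{Symmetrisations}
Let $P=P_n(E,\beta)$. Let a torus $H$ act on $(X,\Omega)$ and on $E$. When $E$ has rank two, there is no evident symmetric obstruction theory on $P$. Following \cite{KLT,BKLT}, we construct one on an affine bundle over $P$.

The complex $\bW=\RHom_\pi(E,\bF)$ on $\fM$ has amplitude $[0,1]$. The scheme $P$ is the truncation of an open substack of its total space. The tangent complex $\bV$ of this substack fits into a triangle
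\begin{equation}\label{triangle}
\bW\xrightarrow{\ i\ }\bV\xrightarrow{\ p\ }\bT\xrightarrow{\ \delta\ }\bW[1].
\end{equation}
Pairs have no infinitesimal automorphisms, so $\bV$ has amplitude $[0,3]$. The intrinsic normal cone $\mathfrak c_P$ embeds in $h^1/h^0(\bV)$.

\begin{lem}\label{isotropy}
The cone $\mathfrak c_P$ is isotropic for $p^*\theta$.
\end{lem}

\begin{proof}
The question is smooth-local on $\fM$. By the Darboux theorem \cite[Theorem 2.10]{BBBJ}, $\fM$ has smooth charts of the following kind. The truncation is cut out of a smooth affine scheme by functions $s_1,\dots,s_r$ with $\sum s_k^2=0$. In the corresponding coordinates $x_k$ on the obstruction bundle, $\theta$ pulls back to $\sum x_k^2$.

Over such a chart write $\bW=[W^0\to W^1]$. Then $P$ is locally cut out of the total space of $W^0$ by the $s_k$ and by a section of $W^1$. The relation $\sum s_k^2=0$ shows that $\sum x_k^2$ vanishes on the normal cone.
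\end{proof}

By Jouanolou's trick there is an $H$-equivariant torsor $g:J\to P$ under a vector bundle, with $J$ affine. We pull \eqref{triangle} back to $J$. Equivariant vector bundles on $J$ are projective objects. So morphisms of perfect complexes on $J$ are chain maps up to homotopy.

\begin{defn}
A \textbf{symmetrisation} is a bounded complex $\bE$ of equivariant vector bundles on $J$, with degreewise split subcomplexes $\bW\subset\bV\subset\bE$ and a symmetric pairing of complexes $\vartheta:\bE\otimes\bE\to\cO[-2]$, such that:
\begin{itemize}
\item $\bW\to\bV\to\bV/\bW$ represents \eqref{triangle};
\item $\vartheta$ vanishes on $\bW\otimes\bV$ and induces $\theta$ on $\bV/\bW$;
\item $\vartheta$ induces a quasi-isomorphism $\bE/\bV\to D\bW$.
\end{itemize}
\end{defn}

Such a complex is self-dual, hence of amplitude $[0,2]$. We orient it by $o$ and the standard orientation of $\bW\oplus D\bW$. Write $j:\bV\to\bE$ for the inclusion.

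\begin{prop}\label{symmetrisation}
Symmetrisations exist. Any two have isomorphic underlying complexes, compatibly with $j$. Under this isomorphism they are joined by a family $\vartheta_\lambda$, $\lambda\in\mathbb A^1$, of oriented nondegenerate forms with $j^*\vartheta_\lambda=p^*\theta$.
\end{prop}

\begin{proof}
Represent $\bW$ by a complex in degrees $0$ and $1$. Represent $\delta$ by a chain map, and $\theta^{-1}$ by a symmetric chain map $\nu:D\bT\to\bT$. On $\bE=\bW\oplus\bT\oplus D\bW$, add the components $\delta$ and $\pm\nu\circ D\delta$ to the differential. Their composite $D\bW\to\bW[2]$ is zero for degree reasons, so $\bE$ is a complex. For the appropriate sign, $\mathrm{id}\oplus\nu\oplus\mathrm{id}$ is a symmetric filtered quasi-isomorphism $D\bE\to\bE$. Take a filtered homotopy inverse and average it with its transpose. This gives $\vartheta$.

Now take any symmetrisation. It gives a triangle
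\[
\bW^\vee[-3]\xrightarrow{\ \alpha\ }\bV\xrightarrow{\ j\ }\bE\xrightarrow{\ \rho\ }D\bW .
\]
Since $\vartheta$ is a pairing of complexes, $p\alpha=\pm\theta^{-1}D\delta$ with a universal sign. This determines $\alpha$, because
\[
\Hom(\bW^\vee[-3],\bW)=H^3(J,\bW\otimes\bW)=0.
\]
So the triangles of two symmetrisations are isomorphic, by the identity on $\bV$ and on $D\bW$. We obtain two forms $\vartheta_0,\vartheta_1$ on one complex $\bE$. Both satisfy
\begin{equation}\label{conditions}
\vartheta(jv,jv')=\theta(pv,pv'),\qquad \vartheta(jiw,e)=\langle w,\rho e\rangle
\end{equation}
in the derived category. Hence so does $\vartheta_\lambda=(1-\lambda)\vartheta_0+\lambda\vartheta_1$.

We check that \eqref{conditions} implies nondegeneracy. Work with the cohomology of the fibres at a closed point, and let $e$ lie in the radical. The second equation gives $\rho e=0$, so $e=jv$. The first gives $pv\in(\ker\delta)^\perp=\im(p\alpha)$. Hence $e=jiw$ for some $w$. By the second equation again, $w$ annihilates $\im\rho=\ker\alpha$. The map $\alpha$ lands in degrees $2$ and $3$, where $p$ is injective. So $\ker\alpha=\ker D\delta$. Therefore $w\in\im\delta$, and $e=0$.

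The isomorphism of triangles identifies the two orientations as trivialisations of $\det\bE$ at each closed point. In this trivialisation, the discriminant of $\vartheta_\lambda$ is an invertible function on $\mathbb A^1$, hence constant. So the trivialisation is an orientation for every $\lambda$.
\end{proof}

Since $J$ is affine, $\mathbb L_J\cong g^*\mathbb L_P\oplus T_g^\vee$, where $T_g$ is the relative tangent bundle. The cone of $j$ has amplitude $[1,2]$. Therefore $\bE\oplus T_g\oplus DT_g$ gives a symmetric obstruction theory on $J$, which is isotropic by Lemma \ref{isotropy}. The map $g^*$ is an isomorphism on Chow groups, and we define $[P]^\vir$ by $g^*[P]^\vir=[J]^\vir$.

For a subtorus $H'\subset H$, the map $J^{H'}\to P^{H'}$ is a torsor under $T_g^\fix$, and we define $[P^{H'}]^\vir$ in the same way. By Proposition \ref{symmetrisation}, these classes do not depend on the symmetrisation. They do not depend on $J$, since two torsors are dominated by their fibre product.

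The subbundle $J^{H'}\subset g^{-1}(P^{H'})$ has normal bundle $T_g^\mov$. Push-forward along it cancels the factor $e(T_g^\mov)$ in the localisation formula for $J$. Thus \eqref{localisation} holds for $P$, and likewise for each $P^{H'}$, with $N$ a half of the moving part of $\bE$. We define $\chi(P,\Ovir\otimes x)$ by \eqref{chi}.

\subsection{The case of stable pairs}
Let $E=\cO$, and let $\mathbb I=[\cO\to\bF]$ be the universal complex. The usual obstruction theory of $P_n(X,\beta)$ has tangent complex $\RHom_\pi(\mathbb I,\mathbb I)_0[1]$. The next statement is a form of Park's compatibility between pairs and sheaves \cite[\S4]{Pa}.

\begin{prop}
The pull-back of $\RHom_\pi(\mathbb I,\mathbb I)_0[1]$ to $J$ is a symmetrisation, once the overall sign of its Serre pairing is suitably fixed. Hence the classes above are the Oh--Thomas classes of $P_n(X,\beta)$, for the orientation induced by $o$.
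\end{prop}

\begin{proof}
The subcomplex $\bF[-1]\subset\mathbb I$ gives $R\mathcal Hom(\mathbb I,\mathbb I)$ a filtration which is self-dual for the trace pairing. Its graded pieces are
\[
\bF[-1],\qquad \cO\oplus R\mathcal Hom(\bF,\bF),\qquad \bF^\vee[1].
\]
Split off the identity, shift, and push forward. We get a self-dual filtration $\bW\subset\bV\subset\RHom_\pi(\mathbb I,\mathbb I)_0[1]$ with $\bV=\RHom_\pi(\mathbb I,\bF)$. The map $j$ is the derivative of the map sending a pair to its complex, so it is compatible with the obstruction theories \cite{STV}.

Up to an overall sign, the induced form on $\bT$ is
\[
\theta(x,x')\pm\theta(x,\tr(x')\,\mathrm{id}).
\]
It remains to show that $x\mapsto\tr(x)\,\mathrm{id}$ vanishes on $J$. This map factors through $\bigoplus_kH^k(\Xb,\cO)\otimes\cO_J[-k]$. Let $\mathcal C\subset X\times J$ be the support of $\bF$. It is proper over the affine scheme $J$ with fibres of dimension at most one. The map $H^k(\Xb,\cO)\to\Ext^k(\bF,\bF)$ factors through $H^k(\mathcal C,\cO)$, so it vanishes for $k\geq2$. The $k$-th component of the trace is Serre dual to $H^{4-k}(\Xb,K_{\Xb})\to\Ext^{4-k}(\bF,\bF\otimes K_{\Xb})$. For the same reason, it vanishes for $k\leq2$. So the composite is zero.
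\end{proof}

\section{\textbf{Descendents}}

\subsection{The descendent algebra}
By a \emph{family} we mean a projective scheme $S$ with trivial $T$-action, together with an equivariant $S$-flat sheaf $\bF$ on $X\times S$ whose support is proper over $S$ with fibres of dimension at most one. The derived restriction of $\bF$ to $X^T\times S$ has compact support. So for $k\in\Z\setminus\{0\}$ and $\gamma\in H^*(X^T,\kk)$ we can define
\[
p_k(\gamma)(\bF)=\int_{X^T}\gamma\cdot\psi^k\big(\bF|_{X^T\times S}\big)\in H^*(S,\kk).
\]
Here $\psi^k$ sends $t^w$ to $t^{kw}$ and multiplies $H^{2i}$ by $k^i$. In particular $\psi^{-1}$ is duality.

By localisation and Riemann--Roch on $X$, the class $\psi^kR\pi_*(\bF\otimes\alpha)$ equals $p_k(\gamma)(\bF)$, for a class $\gamma$ depending only on $k$ and $\alpha$. Using also dual bases of $H^*_c(X^T)$ and $H^*(X^T)$, we get
\begin{equation}\label{kunneth}
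\psi^k\RHom_\pi(\bF_1,\bF_2)=\sum_ip_{-k}(\gamma_i')(\bF_1)\;p_k(\gamma_i'')(\bF_2).
\end{equation}
The sum is finite, and the classes $\gamma_i',\gamma_i''$ depend only on $k$.

Let $\Gamma$ be the group of integral combinations $\mu$ of equivariant line bundles which have rank zero and even degree on every effective class. For $\mu\in\Gamma$ put
\[
\Delta_\mu(\bF)=\det\big(R\pi_*(\bF\otimes\mu)\big)^{1/2}.
\]
Let $\bD$ be the $\kk$-algebra of operations on families generated by the $p_k(\gamma)$ and the $\Delta_\mu$. Let $\bD_-\subset\bD$ be the subalgebra generated by the $p_k(\gamma)$ with $k<0$. For an auxiliary weight $a$, and $\bF_2$ of class $\beta_2$, we have
\begin{equation}\label{coproduct}
\begin{aligned}
p_k(\gamma)(\bF_1\oplus a\bF_2)&=p_k(\gamma)(\bF_1)+a^kp_k(\gamma)(\bF_2),\\
\Delta_\mu(\bF_1\oplus a\bF_2)&=a^{\mu\cdot\beta_2/2}\Delta_\mu(\bF_1)\Delta_\mu(\bF_2).
\end{aligned}
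\end{equation}
So for $f\in\bD$, the class $f(\bF_1\oplus a\bF_2)$ is given by an element of $(\bD\otimes\bD)[a^{\pm1}]$ which depends only on $f$ and $\beta_2$. The powers of $a$ are integral because of the parity condition in the definition of $\Gamma$. In a fixed curve class, we say that $f$ has \emph{weight} $k$ if $f(a\bF)=a^kf(\bF)$.

The equivariant Chern character of a family begins with $\ch_3$. By Grothendieck--Riemann--Roch, that of $\Theta=\RHom_\pi(\bF_1,\bF_2)$ begins with $\ch_2$. Thus
\begin{equation}\label{theta}
\rk\Theta=0,\qquad\det(\Theta)^{1/2}=1,\qquad [a\Theta]=\Lambda_{-1/a}(\Theta^\vee)=\Lambda_{-a}(\Theta).
\end{equation}

\subsection{Tensoring with a line bundle}
Let $L$ be an equivariant ample line bundle on $\Xb$. The formula $(\sigma f)(\bF)=f(\bF\otimes L)$ defines an automorphism $\sigma$ of $\bD$ which preserves weights.

\begin{lem}\label{finite}
Let $f\in\bD$, and fix $\beta$. There is a polynomial $c(x)=\prod_i(x-t^{w_i})$, with half-integral weights $w_i$, such that $c(\sigma)f$ vanishes on all families of class $\beta$.
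\end{lem}

\begin{proof}
It suffices to show that $f(\bF\otimes L^k)=\sum_wt^{kw}u_w(k)$, where the $u_w$ are polynomials in $k$ with values in $H^*(S,\kk)$. We need the finite set of exponents $w$, and a bound on the degrees, to depend only on $f$ and $\beta$. This property is preserved by sums and products. It holds for $p_j(\gamma)$, since $\sigma^kp_j(\gamma)=p_j(\gamma\cdot L^{jk})$.

It remains to treat $\Delta_\mu$. As $\mu$ has rank zero, Grothendieck--Riemann--Roch gives
\[
c_1\big(R\pi_*(\bF\otimes\mu L^k)\big)=c_1\big(R\pi_*(\bF\otimes\mu)\big)+k\xi
\]
in $H_T^2(S)$, where $\xi=\pi_*(\ch_3(\bF)\,c_1(\mu)\,c_1(L))$. On a connected component of $S$ write $\xi=w+\xi_0$, with $w$ a weight and $\xi_0\in H^2(S)$. Then $\Delta_\mu(\bF\otimes L^k)=\Delta_\mu(\bF)\,t^{kw/2}e^{k\xi_0/2}$.

The weight $w$ is the integral of $c_1(\mu)c_1(L)$ over an invariant cycle of class $\beta$. An invariant integral curve $C$ contributes
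\[
(L\cdot C)\,c_1(\mu)|_x+(\mu\cdot C)\,c_1(L)|_{x'} .
\]
Here $x,x'$ are the two ends of the open orbit of $C$, or any points of $C$ if $C\subset X^T$. Since $X^T$ has finitely many components, $w$ takes finitely many values.

Nonequivariantly, $c_1(\mu)c_1(L)$ is a rational combination of classes $[\Sigma]$, where $\Sigma$ is an intersection of two very ample divisors. Curves of bounded degree form a bounded family. So there are finitely many such surfaces $\Sigma_1,\dots,\Sigma_r$ of class $[\Sigma]$, such that every curve of degree at most $\deg\beta$ misses one of them. The class $\pi_*(\ch_3(\bF)[\Sigma])$ vanishes on the open subset of $S$ where the support misses $\Sigma_i$. These $r$ open sets cover $S$, so the $r$-th power of this class is zero. Hence $\xi_0$ is nilpotent of bounded order.
\end{proof}

\section{\textbf{Pairs with two framings}}

\subsection{The localisation identity}
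We treat two theories at once, by a parameter $\eta\in\{0,y\}$. Put $W=R\pi_*\bF$ and $V=R\pi_*(\bF\otimes M)$. For $f\in\bD$ define
\begin{align*}
\langle f\rangle^\eta_{n,\beta}&=\chi\big(P_n(X,\beta),\ \Ovir\otimes\det(W)^{1/2}\,\Lambda_{-\eta}(V^\vee)\,f(\bF)\big),\\
\langle f\rangle^L_{n,\beta}&=\langle\sigma f\rangle^0_{n-L\cdot\beta,\beta}.
\end{align*}
By Proposition \ref{orientation}(2), the second bracket is the invariant of $P_n(L,\beta)$ with insertion $\det(\bW)^{1/2}f(\bF)$. We use the same brackets for arbitrary cohomology classes on the fixed loci. The generating series are
\[
Z^\eta_\beta(f;z)=\sum_nz^n\langle f\rangle^\eta_{n,\beta},\qquad Z_\beta^L(f;z)=\sum_nz^n\langle f\rangle^L_{n,\beta}=z^{L\cdot\beta}Z^0_\beta(\sigma f;z).
\]
By \eqref{parity}, $\kappa+M-\cO$ lies in $\Gamma$, and
\begin{equation}\label{conversion}
\sZ_\beta(\tau;q)=y^{-M\cdot\beta/2}\,Z^y_\beta\big(\tau\,\Delta_{\kappa+M-\cO};\ qy^{-1/2}\big).
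\end{equation}

On $P_{n_1}(\cO,\beta_1)\times P_{n_2}(L,\beta_2)$ let $\bF_1,\bF_2$ be the universal sheaves. Put
\begin{gather*}
U_1=R\pi_*(\bF_1\otimes L^{-1}),\qquad W_2=R\pi_*\bF_2,\\
V_2=R\pi_*(\bF_2\otimes M),\qquad\Theta=\RHom_\pi(\bF_1,\bF_2).
\end{gather*}
The ranks are $n_1-L\cdot\beta_1$, $n_2$, $n_2+M\cdot\beta_2$ and $0$. Define
\begin{equation}\label{kernel}
K(a)=\frac{\Lambda_{-\eta/a}(V_2^\vee)\;\Lambda_{-1/a}(\Theta^\vee)}{\Lambda_{-a}(U_1^\vee)\;\Lambda_{-1/a}(W_2^\vee)}.
\end{equation}
For $\eta=0$, we allow any equivariant ample $L$. For $\eta=y$, we fix a bound on $\deg\beta$ and take $L=\cO(k)$ as in Lemma \ref{vanishing}, so that $V_2$ is a vector bundle.

\begin{prop}\label{identity}
For all $f\in\bD$, $n$ and $\beta$, the finite sum
\[
\Phi_{n,\beta}(a)=\sum_{\substack{n_1+n_2=n\\ \beta_1+\beta_2=\beta}}\Big(\langle\ \rangle^\eta_{n_1,\beta_1}\otimes\langle\ \rangle^L_{n_2,\beta_2}\Big)\Big(f(\bF_1\oplus a\bF_2)\,K(a)\Big)
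\]
is a Laurent polynomial in $a$.
\end{prop}

\begin{proof}
Let $A=\C^*$ with weight $a$, and let $H=T\times A$. Put $E=\cO\oplus aL$ and $P=P_n(E,\beta)$. We first show that
\begin{equation}\label{global}
\Phi_{n,\beta}(a)=\chi(P,\Ovir\otimes x),\qquad x=\det(\bW)^{1/2}\,\Lambda_{-\eta}(V^\vee)\,f(\bF).
\end{equation}

A family of $A$-fixed pairs splits into weight spaces. So $P^A$ is the disjoint union of the products $P_{n_1}(\cO,\beta_1)\times P_{n_2}(L,\beta_2)$, and there $\bF=\bF_1\oplus a\bF_2$. The $A$-fixed part of \eqref{triangle} is the direct sum of the triangles of the two factors. This is compatible with the cones, because direct sum is a morphism of derived stacks. The $A$-moving parts are
\[
\bW^\mov=aW_2\oplus a^{-1}U_1,\qquad \bT^\mov=a\Theta[1]\oplus D(a\Theta[1]).
\]

Use $\bW^\mov-a\Theta$ as the half of the $A$-moving part of $\bE$. By Proposition \ref{orientation}(1), the $A$-fixed part of $\bE$ then has the product orientation. The proof of Proposition \ref{symmetrisation} applies to this fixed part. It lets us replace it, $T$-equivariantly, by the direct sum of symmetrisations of the two factors. Hence the $A$-fixed data contribute $\langle\ \rangle^\eta\otimes\langle\ \rangle^L$ to \eqref{chi}. The $A$-moving data contribute
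\[
\frac{\det(\bW^\mov)^{1/2}}{[\bW^\mov]}\;[a\Theta]\;\Lambda_{-\eta/a}(V_2^\vee),
\]
which equals $K(a)$ by \eqref{theta}. This proves \eqref{global}.

The factor $\Lambda_{-\eta/a}(V_2^\vee)$ is a polynomial in $a^{-1}$. So by \eqref{coproduct} and \eqref{kernel}, $\Phi_{n,\beta}$ lies in $\kk(a)$. Its poles other than $0$ and $\infty$ have the form $a=t^w$, with $t^w$ a character of $T$.

Fix such a character. Let $H_w\subset H$ be the subtorus $a=t^w$, so that $H_w\cong T$ and $H=H_w\times A$. The scheme $S=P^{H_w}$ is the $T$-fixed locus for the framing $\cO\oplus t^wL$. It is therefore projective. It carries an action of $A$ with fixed locus $P^H$. Let $u$ be the equivariant parameter of $A$, and write $\bE|_S=\bE^{H_w}\oplus N_w\oplus DN_w$. Consider the $A$-equivariant integral
\[
I(u)=\int_{[S]^\vir}\frac{\sqrt{\td}(\bE^{H_w})\;x}{[N_w]}.
\]
Here the characters of $H_w$ are regarded as elements of $\kk$. The integrand is defined in the completed $A$-equivariant cohomology of $S$, because $N_w$ has nonzero $H_w$-weights and $y$ is an independent variable. Since $S$ is proper, $I(u)\in\kk[[u]]$.

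On $P^H$ write $\bE^{H_w}=\bE^H\oplus N'\oplus DN'$. We have
\[
\frac{\sqrt{\td}(N'\oplus DN')}{e(N')}=\frac1{[N']}.
\]
Thus \eqref{localisation} turns $I(u)$ into \eqref{chi} for $P$, with $N=N_w+N'$ and $a=t^we^u$. By \eqref{global}, $I(u)=\Phi_{n,\beta}(t^we^u)$. So there is no pole at $a=t^w$.
\end{proof}

\subsection{The two expansions}
For any class $C$ we have
\[
\Lambda_{-x}(C^\vee)=(-x)^{\rk C}\det(C)^{-1}\Lambda_{-1/x}(C).
\]
Together with \eqref{theta}, this gives the following forms of $K(a)$. Near $a=\infty$,
\begin{equation}\label{infinity}
K=(-a)^{L\cdot\beta_1-n_1}\det(U_1)\,\frac{\Lambda_{-\eta/a}(V_2^\vee)\,\Lambda_{-1/a}(\Theta^\vee)}{\Lambda_{-1/a}(U_1)\,\Lambda_{-1/a}(W_2^\vee)}.
\end{equation}
Near $a=0$, for $\eta=0$,
\begin{equation}\label{zero-special}
K=(-a)^{n_2}\det(W_2)\,\frac{\Lambda_{-a}(\Theta)}{\Lambda_{-a}(U_1^\vee)\,\Lambda_{-a}(W_2)}.
\end{equation}
Near $a=0$, for $\eta=y$,
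\begin{equation}\label{zero-general}
K=y^{n_2}\Big(-\frac ya\Big)^{M\cdot\beta_2}\Delta_{2\cO-2M}(\bF_2)\,\frac{\Lambda_{-a/y}(V_2)\,\Lambda_{-a}(\Theta)}{\Lambda_{-a}(U_1^\vee)\,\Lambda_{-a}(W_2)}.
\end{equation}
Each fraction is a power series, in $a^{-1}$ or in $a$, with constant term $1$. By \eqref{kunneth} and the formula $\Lambda_{-x}(C)=\exp(-\sum_{k>0}x^k\psi^kC/k)$, its coefficients are elements of $\bD\otimes\bD$. They do not depend on the $n_i$ or the $\beta_i$.

Fix $f\in\bD$ and $r\in\Z$. Take the terms of $\sum_nz^n\Phi_{n,\beta_1+\beta_2}$ with given $(\beta_1,\beta_2)$. Let $A_{\beta_1,\beta_2}$ be the coefficient of $a^r$ in their expansion at $0$. Let $B_{\beta_1,\beta_2}$ be the coefficient of $a^r$ in their expansion at $\infty$. Proposition \ref{identity} gives
\begin{equation}\label{recursion}
\sum_{\beta_1+\beta_2=\beta}A_{\beta_1,\beta_2}=\sum_{\beta_1+\beta_2=\beta}B_{\beta_1,\beta_2}\qquad\text{in }\kk((z)).
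\end{equation}

\begin{lem}\label{shape}
The terms of \eqref{recursion} have the following form, with $f',f''\in\bD$.
\begin{enumerate}
\item $B_{\beta_1,\beta_2}$ is a finite $\kk[z^{\pm1}]$-linear combination of series $Z^L_{\beta_2}(f'';z)$.
\item For $\eta=0$, $A_{\beta_1,\beta_2}$ is a finite $\kk[z^{\pm1}]$-linear combination of series $Z^0_{\beta_1}(f';z)$.
\item For $\eta=y$, $A_{\beta_1,\beta_2}$ is a finite sum of products $Z^y_{\beta_1}(f';z)\,Z^L_{\beta_2}(f'';yz)$.
\end{enumerate}
Suppose that $f\in\bD_-$. Then in (1) and (2) we may take $f',f''\in\bD_-$. Moreover, the combination in (1) is independent of $\beta_2$, and that in (2) is independent of $\beta_1$.
\end{lem}

\begin{proof}
The powers of $a$ in $f(\bF_1\oplus a\bF_2)$ are bounded independently of $n_1$ and $n_2$. By \eqref{infinity}, large $n_1$ do not contribute to $B_{\beta_1,\beta_2}$. For $n_1\ll0$ the moduli space is empty. For each of the finitely many remaining $n_1$, the coefficient of $a^r$ is a finite sum of products of a class on $P_{n_1}(X,\beta_1)^T$ with some $f''(\bF_2)$. Neither factor depends on $n_2$. Integrating and summing over $n_2$ gives (1).

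The same argument with \eqref{zero-special}, and with the two factors exchanged, gives (2). In \eqref{zero-general}, the only dependence on $n_1$ and $n_2$ is the factor $y^{n_2}$. This gives (3).

By \eqref{kunneth}, the sheaf $\bF_2$ enters \eqref{infinity} only through the $p_k(\gamma)$ with $k<0$. The same holds for $\bF_1$ in \eqref{zero-special}. For $f\in\bD_-$, the expansion of $f(\bF_1\oplus a\bF_2)$ does not depend on the curve classes. The last assertions follow.
\end{proof}

For $r=0$, two of the terms are explicit. If $\beta_2=0$, then $K=1/\Lambda_{-a}(U_1^\vee)$, so
\begin{equation}\label{leading}
A_{\beta,0}=Z^\eta_\beta(f;z).
\end{equation}
If $\beta_1=0$ and $\eta=0$, then $K=1/\Lambda_{-1/a}(W_2^\vee)$. Let $f_k$ be the part of $f$ of weight $k$ in the class $\beta$. Then
\begin{equation}\label{projector}
B_{0,\beta}=Z_\beta^L(\Pi f;z),\qquad \Pi f=\sum_{k\geq0}f_k\cdot\mathrm{Sym}^k(W^\vee).
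\end{equation}
The element $\Pi f$ has weight zero. If $f$ has weight zero, then $\Pi f=f$.

\section{\textbf{Rationality of the stable pair series}}

Let $R_0\subset\kk((z))$ be obtained from $\kk[z^{\pm1}]$ by inverting all $1-t^wz^k$, with $k\geq1$ and $w$ a half-integral weight. Let $R_y$ be obtained from $R_0$ by also inverting all $1-t^w(yz)^k$. By \eqref{conversion}, the first theorem of the introduction follows from the next statement.

\begin{thm}\label{main}
For all $\beta$ and all $f\in\bD$, we have $Z^y_\beta(f;z)\in R_y$.
\end{thm}

\subsection{The case without the tautological insertion}

\begin{prop}\label{special}
For all $\beta$ and all $f\in\bD$, we have $Z^0_\beta(f;z)\in R_0$.
\end{prop}

\begin{proof}
We use induction on $\deg\beta$. For $\beta=0$ the series is a constant. Let $\beta\neq0$, and put $d=L\cdot\beta>0$.

Apply \eqref{recursion} with $\eta=0$ and $r=0$. By Lemma \ref{shape} and induction, all terms other than $A_{\beta,0}$ and $B_{0,\beta}$ lie in $R_0$. So \eqref{leading} and \eqref{projector} give
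\begin{equation}\label{congruence}
Z^0_\beta(f)\equiv z^dZ^0_\beta(\sigma\Pi f)\pmod{R_0}.
\end{equation}
Since $\sigma\Pi f$ has weight zero, it suffices to treat $f$ of weight zero.

For such $f$, iterating \eqref{congruence} gives $Z^0_\beta(\sigma^kf)\equiv z^{-kd}Z^0_\beta(f)$ for all $k\geq0$. Let $c$ be the polynomial of Lemma \ref{finite}. Then
\[
c(z^{-d})\,Z^0_\beta(f)\equiv Z^0_\beta\big(c(\sigma)f\big)=0\pmod{R_0}.
\]
The element $c(z^{-d})=\prod_iz^{-d}(1-t^{w_i}z^d)$ is a unit of $R_0$. Hence $Z^0_\beta(f)\in R_0$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
Again we use induction on $\deg\beta$. Apply \eqref{recursion} with $\eta=y$ and $r=0$. By \eqref{leading},
\[
Z^y_\beta(f)=\sum_{\beta_1+\beta_2=\beta}B_{\beta_1,\beta_2}-\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_2\neq0}}A_{\beta_1,\beta_2}.
\]
The first sum lies in $R_0$, by Lemma \ref{shape}(1) and Proposition \ref{special}. By Lemma \ref{shape}(3), the second is a finite sum of products $Z^y_{\beta_1}(f';z)\,Z^L_{\beta_2}(f'';yz)$ with $\deg\beta_1<\deg\beta$. The first factor lies in $R_y$ by induction. The second lies in $R_y$ by Proposition \ref{special}.
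\end{proof}

\subsection{The product formula}

\begin{thm}\label{product}
Let $M=\cO_X$ and $\kappa=0$. The coefficient of $Q^\beta$ in $\log\sum_\beta Q^\beta\sZ_\beta(1;q)$ has the form
\[
\ell_\beta(q)+\sum_{n>0}N_{n,\beta}\,(y^{-n/2}-y^{n/2})\,q^n,
\]
where $\ell_\beta\in\kk[q^{\pm1}]$, $N_{n,\beta}\in\Q(t^{1/2})$ and $N_{n+\dv(\beta),\beta}=N_{n,\beta}$. In particular, its poles away from $0$ and $\infty$ are simple and satisfy $(qy^{\pm1/2})^{\dv(\beta)}=1$.
\end{thm}

\begin{proof}
We work modulo the $Q^\beta$ of degree greater than a fixed bound. Let $R$ be the ring of $\kk[z^{\pm1}]$-linear combinations of the $Q^\beta$. Let $\fm\subset R$ be the nilpotent ideal generated by the $Q^\beta$ with $\beta\neq0$. Write $Z^\bullet(f)=\sum_\beta Q^\beta Z^\bullet_\beta(f;z)$. Let $\mathcal M$ be the $R$-module spanned by all $Z^0(f)$ and $Z^L(f)$ with $f\in\bD_-$. We claim that
\begin{equation}\label{cyclic}
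\mathcal M=R\cdot Z^0(1).
\end{equation}

Let $\eta=0$, and let $f\in\bD_-$ have weight $-k$. Multiply \eqref{recursion} by $Q^\beta$ and sum over $\beta$. By the last part of Lemma \ref{shape}, the terms $A_{\beta_1,\beta_2}$ with $\beta_2\neq0$ add up to an element of $\fm\mathcal M$. So do the terms $B_{\beta_1,\beta_2}$ with $\beta_1\neq0$. With $U=R\pi_*(\bF\otimes L^{-1})$, what remains is
\[
Z^0\big(f\cdot\mathrm{Sym}^r(U^\vee)\big)\equiv Z^L\big(f\cdot\mathrm{Sym}^{-k-r}(W^\vee)\big)\pmod{\fm\mathcal M}.
\]
Here negative symmetric powers are zero.

If $k>0$, the choices $r=0$ and $r=-k$ give $Z^0(f)\equiv0$ and $Z^L(f)\equiv0$. The part of $\bD_-$ of weight zero is $\kk$, and $f=1$, $r=0$ gives $Z^L(1)\equiv Z^0(1)$. So $\mathcal M=R\cdot Z^0(1)+\fm\mathcal M$. As $\fm$ is nilpotent, \eqref{cyclic} follows.

Write $\log Z^0(1)=\sum_\beta Q^\beta G_\beta(z)$. The series $Z^L(1)$ is obtained from $Z^0(1)$ by the substitution $Q^\beta\mapsto z^{L\cdot\beta}Q^\beta$. By \eqref{cyclic}, their quotient lies in $1+\fm$. Taking logarithms, we get
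\[
(1-z^{L\cdot\beta})\,G_\beta(z)\in\kk[z^{\pm1}].
\]
This holds for every equivariant ample $L$. Every line bundle on $X$ is the restriction of a difference of two such. So the coefficients of $G_\beta$ are eventually periodic with period $\dv(\beta)$. Let $N_{n,\beta}$ be the periodic sequence that agrees with them for large $n$. It does not involve $y$.

Now take $\eta=y$, $f=1$ and $r=0$. Since $M=\cO_X$, formula \eqref{zero-general} gives $K(0)=y^{n_2}$. So the left side of \eqref{recursion} sums to $Z^y(1;z)\,Z^L(1;yz)$. By Lemma \ref{shape}(1), the right side sums to an element of $\mathcal M$. By \eqref{cyclic},
\[
Z^y(1;z)\in(1+\fm)\cdot\frac{Z^0(1;z)}{Z^0(1;yz)}.
\]
Thus the coefficient of $Q^\beta$ in $\log Z^y(1;z)$ differs from $G_\beta(z)-G_\beta(yz)$ by a Laurent polynomial. It remains to substitute $z=qy^{-1/2}$.
\end{proof}

\subsection{The cohomological series}
For $\gamma\in H^*_T(X)$ put $\ch_i(\gamma)=\pi_*(\ch_i(\bF)\,\gamma)$. Let $m$ be the equivariant parameter of an extra torus acting trivially on $X$.

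\begin{cor}\label{cohomology}
For every equivariant line bundle $M$, the series
\[
\sum_nq^n\int_{[P_n(X,\beta)]^\vir}e\big(M^{[n]}\otimes e^{-m}\big)\prod_j\ch_{i_j}(\gamma_j)
\]
is a rational function of $q$, with poles only at $0$ and at roots of unity.
\end{cor}

\begin{proof}
By localisation on $X$ and linearity, we may replace each $\ch_i(\gamma)$ by $\int_{X^T}\gamma\ch_i(\bF)$. Now $\gamma$ is a homogeneous rational class on one component of $X^T$, and $\ch_i$ is still equivariant. Let $\tau$ be the resulting product.

Substitute $t^w=e^{bw}$ and $y=e^{bm}$, and multiply $H^j(P_n(X,\beta)^T)$ by $b^{j/2}$. Up to a power of $b$ depending only on $\gamma$, the class $p_k(\gamma)$ becomes
\[
\sum_l(kb)^l\int_{X^T}\gamma\ch_l(\bF).
\]
By the Vandermonde determinant, a rational combination of $p_1(\gamma),\dots,p_{i+1}(\gamma)$ begins with the term $l=i$. So some $f\in\bD$ becomes $b^s(\tau+O(b))$, with $s$ independent of $n$.

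In \eqref{chi}, the integral and the factor $1/[N]$ together contribute $b^{-n}$, since the virtual dimension is $n$. The factor $\Lambda_{-y}(V^\vee)$ has leading term $b^{n+M\cdot\beta}e(V\otimes e^{-m})$. Hence our series is the coefficientwise limit of $b^{-s-M\cdot\beta}Z^y_\beta(f;q)$ as $b\to0$.

By Theorem \ref{main}, $Z^y_\beta(f;q)$ becomes a Laurent polynomial after multiplication by finitely many factors $1-t^wq^k$ and $1-t^w(yq)^k$. Each such factor tends to $1-q^k$. So the limit becomes a Laurent polynomial after multiplication by the factors $1-q^k$.
\end{proof}

\subsection{The parity condition}\label{example}
Let $X$ be the total space of $\cO(-1)^{\oplus2}\oplus\cO$ over $\PP^1$. Let $T$ be the two-dimensional torus which scales the fibres and preserves $\Omega$, and let $t$ be its weight on the last summand. Take $\beta=[\PP^1]$ and $M=\cO_{\PP^1}(1)$.

Then $P_n(X,\beta)=\PP^{n-1}\times\C$ is smooth of the expected dimension, with $W=\cO(1)^{\oplus n}$ and $V=\cO(1)^{\oplus(n+1)}$. The choice $\kappa=0$ violates \eqref{parity}. With $z=qy^{-1/2}$, the series \eqref{series} is then, up to an overall sign,
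\[
\frac{y^{-1/2}}{[t]}\sum_{n\geq1}z^n\operatorname*{Res}_{x=1}\frac{(x-y)^{n+1}}{(x-1)^n}\,\frac{dx}{x^{3/2}}=\frac{y^{-1/2}(1-y)^2\,z}{[t]\,(1-z)^{3/2}(1-yz)^{3/2}}.
\]
To see this, sum the geometric series and take the residue at $x=(1-yz)/(1-z)$. This function is not rational. The choice $\kappa=\cO-M$ satisfies \eqref{parity} and replaces $x^{3/2}$ by $x^2$. The denominator then becomes $[t](1-z)(1-yz)^2$, in agreement with Theorem \ref{main}.

\end{document}
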